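\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fn{\mathfrak n}
\def\fs{\mathfrak s}\def\su{\mathfrak{su}}
\def\N{\mathcal N}\def\eps{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Rauzy--Veech groups of the Veech--McMullen family]{Exact and cocompact monodromy for the Veech--McMullen family of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
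Avila, Matheus and Yoccoz proved Zariski density for the unitary blocks of the Rauzy--Veech groups of cyclic covers with $\ell$ finite branch points. The block attached to a root of unity of order $d$ is now known to be arithmetic when $\ell>d$. We determine the group exactly in that range, up to finitely many pairs $(\ell,d)$, and we do the same on the whole homology. We then prove arithmeticity for infinitely many pairs with $\ell\le d$, where the ambient lattice is cocompact and has no unipotent elements. These include all $\ell$ when $d=8,9,10,12$, and all $\ell\ge 4d/9$ for infinitely many $d$.
\end{abstract}
\maketitle
\tableofcontents

\section{The Veech--McMullen family and its Rauzy--Veech groups}

\subsection{Definitions and notation}

Fix $k\ge2$ and $\ell\ge3$. The Veech--McMullen family consists of the curves $y^{2k}=(z-z_1)\cdots(z-z_\ell)$, with distinct $z_i$, together with the forms $c\,dz/y^k$. In \cite{AMY}, Avila, Matheus and Yoccoz encode its Kontsevich--Zorich cocycle by the \emph{Rauzy--Veech group} $RV(k,\ell)$, which acts on the first real homology of one of these curves. This group preserves a decomposition $H_1\oplus\dots\oplus H_k$, where $y\mapsto e^{i\pi/k}y$ has eigenvalues $e^{\pm i\pi r/k}$ on $H_r$. For $0<r<k$ we put
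$$\zeta=e^{-i\pi r/k},\qquad d=\text{the order of }\zeta=2k/\gcd(r,2k)\ge3 .$$
(The letter $d$ has another meaning in \cite{AMY}.)

Let $R$ be a commutative $\Z[t^{\pm1}]$-algebra with an involution such that $\bar t=t^{-1}$. On $R^\ell$, with basis $x_1,\dots,x_\ell$, define a linear form $\eps$ and a sesquilinear form $T$, linear in the first variable, by
$$\eps(x_i)=1,\qquad T(x_i,x_j)=\begin{cases}1-t& i<j,\\ 1& i=j,\\ 0& i>j.\end{cases}$$
Let $G_\ell(R)$ be the group of all automorphisms of $R^\ell$ preserving $\eps$ and $T$, and let $L=\ker\eps$. As recalled in Section \ref{s.burau}, $H_r$ is obtained from $L$ by setting $t=e^{-i\pi r/k}$ and dividing by the radical of $T|_L$. So $G_\ell(\Z[t]/(t^{2k}-1))$ acts on the whole homology. For $r<k$, the group $G_\ell(\Z[\zeta])$ acts on $H_r$, preserving a hermitian $\Z[\zeta]$-lattice.

\begin{definition}
The group $RV(k,\ell)|_{H_r}$ is \emph{arithmetic} if it has finite index in the unitary group of this lattice. This depends only on $(\ell,d)$.
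\end{definition}

\subsection{Earlier work}

For the hyperelliptic block $H_k$, the group is known exactly \cite{AC,AMYh}. For $r<k$, the main theorem of \cite{AMY} concerns density in the special unitary group of $H_r$: Zariski density in general, and ordinary density when the form is definite.

McMullen \cite[Question 11.1]{Mc} asked when these groups are arithmetic. Venkataramana \cite{V2} proved that they are for $\ell>2d$, and for all $\ell$ if $d\in\{3,4,6\}$. Menet and Nguyen \cite{MN} reached $\ell>d$. These proofs use unipotent elements and do not identify the group. Towards such an identification, Salter \cite{Sa} described the $(t-1)$-adic closure of the Burau image, and Nesterov \cite{Ne} computed the image modulo odd primes $p\ne d$ for prime $d$.

For $\ell\le d$, one Galois conjugate of the form is definite. The integral unitary group is then a cocompact lattice and has no unipotent elements. The arithmetic cases that we know of in the literature for this range are finite in number: they are finite groups, or lattices of real rank one of Deligne and Mostow \cite{DM,Mo}. The pair $(\ell,d)=(4,18)$ is not arithmetic \cite{Mc}.

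\subsection{Statement of the main results}

The first result identifies the group.

\begin{theorem}\label{t.A}
\begin{itemize}
\item[(a)] Let $\ell>2k$, and $\ell>4k$ if $k\in\{2,3\}$. Then $RV(k,\ell)$ is the image of the entire group $G_\ell(\Z[t]/(t^{2k}-1))$.
\item[(b)] Let $\ell>d$, and $\ell>2d$ if $d\in\{3,4,6\}$. Then $RV(k,\ell)|_{H_r}$ is the image of the group of those $g\in G_\ell(\Z[\zeta])$ such that, for some integer $j$, one has $\det g=(-\zeta)^j$ and $g$ is congruent modulo $1-\zeta$ to a permutation matrix of sign $(-1)^j$.
\end{itemize}
\end{theorem}

The congruence in (b) is vacuous unless $d$ is a prime power. The second result goes below the threshold $\ell>d$.

\begin{theorem}\label{t.B}
The group $RV(k,\ell)|_{H_r}$ is arithmetic in the following cases.
\begin{itemize}
\item[(a)] $d\in\{5,8,9,10,12\}$ and $\ell$ is arbitrary, or $d=14$ and $\ell\neq5$.
\item[(b)] $d=md_0$ and $\ell\ge m\ell_0$, where $(\ell_0,d_0)$ is one of
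$$(7,8),\quad(7,10),\quad(7,12),\quad(7,14),\quad(8,18),\quad(16,30),$$
and $m=p_1\cdots p_s$ is a product of $s\ge0$ integers $p_i\ge2$ satisfying $2p_i+3\le \ell_0\,p_1\cdots p_{i-1}$.
\end{itemize}
\end{theorem}

For instance, $\ell\ge7d/8$ suffices for $d=2^a$ with $a\ge3$. Likewise $\ell\ge4d/9$ suffices for $d=9\cdot2^a$ with $a\ge1$, and for $d=a!$ with $a\ge6$. One obtains cocompact lattices of unbounded real rank, over fields of unbounded degree. The case $(\ell,d)=(5,12)$ says that $RV(6,5)|_{H_5}$ is a cocompact lattice in $U(2,2)$. Together with \cite{V2} for $d=3,4,6$, part (a) gives:

\begin{corollary}
If $k\le6$, then $RV(k,\ell)|_{H_r}$ is arithmetic for all $\ell$ and all $0<r<k$.
\end{corollary}

\begin{remark}
These theorems fall short of a complete answer to McMullen's question. We do not decide, for example, the pairs $4\le\ell\le d$ with $d\ge7$ prime. We also do not compute the index when $\ell\le d$, or in the finitely many cases with a factor of rank one excluded from Theorem \ref{t.A}.
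\end{remark}

\subsection{Organization of the paper}

Section \ref{s.burau} translates the problem into one about Burau matrices. Section \ref{s.exact} proves Theorem \ref{t.A}. Section \ref{s.stab} establishes two finite index criteria for subgroups of cocompact unitary lattices. They rest on Ratner's theorem: the lattice has no unipotent elements, but the real stabilizers of isotropic vectors do. Section \ref{s.ind} deduces Theorem \ref{t.B}, by one induction on $\ell$ and another on $d$.

\section{Homology groups and Burau matrices}\label{s.burau}

\subsection{The operators}

A check on basis vectors gives
\begin{equation}\label{e.sym}
T(x,y)-t\,\overline{T(y,x)}=(1-t)\,\eps(x)\overline{\eps(y)} .
\end{equation}
If $y\in L$, and $\alpha$ is a unit with $T(y,y)=\alpha+t\bar\alpha$, it follows that the reflection
$$s_{y,\alpha}(x)=x-\alpha^{-1}T(x,y)\,y$$
lies in $G_\ell(R)$. Put $e_i=x_i-x_{i+1}$ and $\sigma_i=s_{e_i,1}$. Then
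$$\sigma_ix_i=(1-t)x_i+tx_{i+1},\qquad \sigma_ix_{i+1}=x_i,$$
and $\sigma_i$ fixes the other $x_j$. This is the Burau representation of the braid group $B_\ell$, and $T$ is a version of Squier's form \cite{Sq}. We have $\det\sigma_i=-t$, $\sigma_ie_i=-te_i$ and $\sigma_{i+1}\sigma_ie_{i+1}=e_i$. Modulo $1-t$, a braid acts by its permutation.

Let $M_m$ be the span of $x_1,\dots,x_m$, and let $v_m=\sum_{i\le m}t^{i-1}x_i$. Then $T(v_m,x)=\overline{\eps(x)}$ on $M_m$. The full twist $\tau_m$ on the first $m$ strands fixes $x_j$ for $j>m$, and
\begin{equation}\label{e.twist}
\tau_m x=t^mx+(1-t)\eps(x)v_m\qquad(x\in M_m).
\end{equation}
Over a field with $t\ne1$, the radical of $T|_L$ is zero if $t^\ell\neq1$, and is spanned by $v_\ell$ otherwise.

\subsection{Relation with the Rauzy--Veech group}

\begin{proposition}\label{p.ident}
The group $RV(k,\ell)$ is the image of $B_\ell$ acting on the sum, over $0<r\le k$, of the spaces $L/\mathrm{rad}$ at $t=e^{-i\pi r/k}$. The scalars are $\C$ for $r<k$ and $\R$ for $r=k$.
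\end{proposition}

\begin{proof}
Let $Z_1,\dots,Z_{\ell-1}\in H_r$ be the classes $V_{\cos}(p,r)$ of \cite{AMY}, in increasing order of $p$. By \cite[\S3.3, \S3.7]{AMY}, whose computation also applies to $r=k$, the $j$-th generator of $RV(k,\ell)$ sends $Z_i$ to $Z_i-Z_j$, $-tZ_j$ or $Z_i-tZ_j$, according as $i<j$, $i=j$ or $i>j$.

Put $f_j=x_j-x_\ell$. In these three cases $T(f_i,f_j)$ equals $1$, $1+t$ and $t$. So the map $f_i\mapsto Z_i$ intertwines $s_{f_j,1}$ with the $j$-th generator. The $s_{f_j,1}$ generate the same group as the $\sigma_j$, because $f_{\ell-1}=e_{\ell-1}$, $\sigma_jf_{j+1}=f_j$ and $s_{f_{j+1},1}f_j=e_j$.

An invariant subspace not contained in the radical contains some $e_i$, hence all of them. So the kernel of our map lies in the radical. Since $\dim H_r=\dim L/\mathrm{rad}$, the proposition follows.
\end{proof}

For $t\neq-1$, the form $T/(1+t)$ is hermitian on $L$, and each $e_i$ has norm $1$. At $t=e^{\pm2\pi i\theta}$, with $0<\theta<1/2$, its positive and negative indices are \cite{AMY,Mc}
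\begin{equation}\label{e.sign}
\lceil\ell(1-\theta)\rceil-1\quad\text{and}\quad\lceil\ell\theta\rceil-1 .
\end{equation}

\section{Matrices in the case $\ell>d$}\label{s.exact}

\subsection{Setting}

\begin{itemize}
\item $d\ge3$ and $\ell>d$, with $\ell>2d$ if $d\in\{3,4,6\}$.
\item $f$ is either the cyclotomic polynomial $\Phi_d$ or $1+t+\dots+t^{d-1}$, and $R=\Z[t]/(f)$.
\item $\fa$ is the ideal generated by the non-zero-divisor $1-t$, and $w=(1-t)(1-\bar t)$.
\item $SK(R)$ is the group of $g\in G_\ell(R)$ with $\det g=1$ and $g\equiv1\bmod\fa$.
\item $\Gamma$ is the image of $B_\ell$, and $\Pi\subset SK(R)$ is its normal subgroup formed by the images of pure braids that have determinant $1$.
\end{itemize}

\begin{theorem}\label{t.SK}
One has $\Pi=SK(R)$.
\end{theorem}

We will show that $\Pi$ is dense for the congruence topology and contains a congruence subgroup.

The fixed ring of the involution is $R^+=\Z[w]$. Indeed, if $\deg f=2h+1$, then $t^{-h},\dots,t^h$ is a basis of $R$. If $\deg f$ is even, then $R=\Z[w]+t\Z[w]$ and $t-\bar t$ is not a zero divisor.

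\subsection{Unipotent elements}

Let $u=v_d$, and let $\delta(x)$ be the sum of the first $d$ coordinates of $x$. Then $T(u,x)=\overline{\delta(x)}$ and $T(x,u)=t\delta(x)$. The module $W=L\cap\ker\delta$ has basis $(e_i)_{i\ne d}$ and contains $u$. For $y\in W$ and $c+t\bar c=T(y,y)$, consider the Eichler transformation
$$\eta(y,c)\,x=x+\delta(x)y-\big(T(x,y)+c\,\delta(x)\big)u .$$
By \eqref{e.sym} it lies in $G_\ell(R)$. It is unipotent, and
\begin{equation}\label{e.law}
\eta(y,c)\,\eta(y',c')=\eta\big(y+y',\,c+c'+T(y',y)\big).
\end{equation}
If $g\in G_\ell(R)$ and $gu=\alpha u$, then
\begin{equation}\label{e.conj}
g\,\eta(y,c)\,g^{-1}=\eta(\bar\alpha\, gy,\ \alpha\bar\alpha c).
\end{equation}
For $y=\sum y_ie_i$, one admissible value of $c$ is $\sum(y_i-y_{i+1})\bar y_i$. Let $U(R)$ be the group of the $\eta(y,c)$ with $y\in\fa W$ and $c\in\fa$.

\begin{lemma}\label{l.U}
The group $\Pi$ contains $U(R)$.
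\end{lemma}

\begin{proof}
As in \cite{V2}, we use commutators of a generator with a full twist. By \eqref{e.twist},
$$\tau_{d-1}e_{d-1}=\bar t\,\big(e_{d-1}+t(1-t)u\big),\qquad \tau_{d+1}e_{d+1}=e_{d+1}+(1-t)u,$$
the second formula being relevant only if $\ell\ge d+2$. For $i\ne d$, direct substitution gives $s_{e_i+\lambda u,1}=\sigma_i\,\eta(\bar\lambda e_i,t\lambda\bar\lambda)$. Hence, for $i=d\pm1$, the element $\sigma_i^{-1}\tau_i\sigma_i\tau_i^{-1}$ of $\Pi$ has the form $\eta(\pm t^j(1-t)e_i,tw)$.

Conjugating by $B_d\times B_{\ell-d}$, which fixes $u$, we get such elements for all $i\neq d$ and all $j$. By \eqref{e.law}, for every $y\in\fa W$ there is $c\in\fa$ with $\eta(y,c)\in\Pi$.

It remains to treat $\eta(0,c)$ with $c\in\fa$ and $c+t\bar c=0$, that is, $c=(1-t)b$ with $b\in R^+$. The twist $\tau_d$ gives $b=-1$. For $b'\in R^+$, the commutator of elements with vectors $(1-t)e_1$ and $-(1-t)b'e_2$ gives $b=wb'$. Finally $R^+=\Z+wR^+$.
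\end{proof}

Put $u'=-\sigma_du=e_d-u$. Then $u$ and $u'$ are isotropic, and $T(u,u')=\delta(u')=1$. Let $P=Ru\oplus Ru'$. Every $x$ is written uniquely as $T(x,u')u+\delta(x)u'+x_0$ with $x_0\in P^\perp$. For a unit $\alpha$, define $D(\alpha)\in G_\ell(R)$ by
$$u\mapsto\alpha u,\qquad u'\mapsto\bar\alpha^{-1}u',\qquad\text{identity on }P^\perp .$$

\subsection{The local groups}

Each ring $R\otimes\Z_p$ is a product of rings $S$ with involution, where $S$ is either local or a product of two local rings exchanged by the involution. Fix such an $S$, and use the above notation over $S$. Either $\fa=S$, or $S$ is local and $\fa$ lies in its maximal ideal. All congruences below are modulo $\fa$. We write:
\begin{itemize}
\item $K$ for the group of $g\in G_\ell(S)$ with $g\equiv1$, and $K_P$ for its subgroup acting trivially on $P^\perp$;
\item $U=U(S)$, $U^-=\sigma_dU\sigma_d^{-1}$, and $\N$ for the group generated by the $\Gamma$-conjugates of $U$;
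\item $D$ for the group of the $D(\alpha)$ with $\alpha\equiv1$.
\end{itemize}
An element of $K_P$ fixing $u$ is some $\eta(0,c)\in U$. Therefore an element of $K_P$ fixing $u'$ lies in $U^-$. An example is the map $n_b:u\mapsto u+(1-\bar t)bu'$, for $b\in S^+$.

\begin{lemma}\label{l.move}
\begin{itemize}
\item[(i)] Suppose that $x\equiv x'$, $\eps(x)=\eps(x')$, $T(x,x)=T(x',x')$, and that $\delta(x)=\delta(x')$ is a unit. Then some element of $U$ sends $x$ to $x'$.
\item[(ii)] If $\fa=S$ and $T(x,L)=S$, then $\delta(gx)$ is a unit for some $g\in\N$.
\end{itemize}
If the vectors lie in $P$, these elements can be chosen in $K_P$.
\end{lemma}

\begin{proof}
(i) Rescale so that $\delta(x)=1$. Put $y=x'-x\in\fa W$ and $c=-T(x,y)$. The equality of the norms reads $T(y,y)=c+t\bar c$, and $\eta(y,c)x=x'$. If $x,x'\in P$, then $y\in Su$.

(ii) Write $x=au+bu'+x_0$. The elements $a,b$ and the ideal $T(x_0,L\cap P^\perp)$ generate $S$. For $y\in L\cap P^\perp$, the map $\eta(y,c)$ replaces $(a,b)$ by $(a-T(x_0,y)-cb,\,b)$. Choosing $y$ in each local factor, we arrange that $a$ and $b$ generate $S$. This step is not needed if $x\in P$.

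Next, $n_\lambda$ replaces $b$ by $b+(1-\bar t)\lambda a$. Each maximal ideal forbids at most one residue of $\lambda$. If $S$ is local, $\lambda=0$ or $\lambda=1$ works. Otherwise $S^+$ maps isomorphically to both local factors, and their residue field contains the three distinct elements $0,1,t$. So some $\lambda$ works.
\end{proof}

\begin{proposition}\label{p.local}
The group $\N$ is normal in $K$, and $K=\N D$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\N$ is normal in $K$, and $K_P\subset\N D$.} Let $g\in K$. After multiplying $g$ on the left by an element of $\N$, the number $\beta=\delta(gu')$ is a unit. This is automatic if $\fa\neq S$, and follows from Lemma \ref{l.move}(ii) otherwise. By Lemma \ref{l.move}(i) we may further assume $gu'=\beta u'$. Such a $g$ normalizes $U^-$, by \eqref{e.conj}. So all $K$-conjugates of $U^-$ lie in $\N$. As $\Gamma$ normalizes $K$ and $\N$, the group $\N$ is normal in $K$.

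If $g\in K_P$, these modifications stay in $K_P$, and at the end $D(\bar\beta)g\in U^-$. Thus $K_P\subset\N D$. More precisely,
\begin{equation}\label{e.cell}
g\in K_P,\quad \beta=\delta(gu')\text{ a unit}\quad\Longrightarrow\quad g\in\N D(\bar\beta^{-1}).
\end{equation}

\emph{Step 2: $\Gamma$ normalizes $\N D$.} Conjugation by $\sigma_d^{\pm1}$ sends $D$ into $K_P$. For $i\ne d$, the commutator of $\sigma_i^{\pm1}$ with an element of $D$ lies in $K$, fixes $u$, and acts trivially on $\ker\delta/Su$. Elements of $U$ have the same properties. By Lemma \ref{l.move}(i), after multiplication by an element of $U$ the commutator also fixes $u'$. It then preserves $P^\perp\simeq\ker\delta/Su$, so it is the identity.

\emph{Step 3: if $y\equiv e_i$, $\alpha\equiv1$ and $T(y,L)=S$, then $s_{y,\alpha}\in\sigma_i\N D$.} By Step 2 we may assume $i=d$, and we may replace $y$ by any vector of $\N y$. As in Step 1, we arrange that $\delta(y)$ is a unit. The component $y_0$ of $y$ in $P^\perp$ lies in $\fa W$, and an element $\eta(-y_0/\delta(y),c)$ of $U$ moves $y$ into $P$. Then $s_{y,\alpha}\in\sigma_dK_P$.

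\emph{Step 4: induction.} Let $K_m$ be the subgroup of $K$ fixing $x_{m+1},\dots,x_\ell$. It preserves $M_m=\{y: T(x_j,y)=0\text{ for all }j>m\}$, and $K_1$ is trivial. Let $m\ge2$, $g\in K_m$ and $x=gx_m$. It suffices to send $x$ to $x_m$ by an element of $K_m\cap\N D$.

Suppose that $z\in B_mx_m$ and that $\alpha=1-T(x,z)$ is a unit. Put $y=z-x$. By \eqref{e.sym}, $T(y,y)=\alpha+t\bar\alpha$. The reflection $s_{y,\alpha}$ sends $x$ to $z$ and fixes $x_{m+1},\dots,x_\ell$.

If $\fa\ne S$, take $z=x_{m-1}$. Then $y\equiv e_{m-1}$ and $\alpha\equiv1$, so $\sigma_{m-1}^{-1}s_{y,\alpha}$ is the required element.

Now let $\fa=S$. Then $\Gamma\subset\N D$ by Steps 1 and 2, since $\sigma_d\in K_P$. If $m=\ell$, use Lemma \ref{l.move}(ii) and $D$ to move both $x$ and $x_\ell$ to vectors with $\delta=1$, and apply Lemma \ref{l.move}(i).

If $m<\ell$, it is enough to find $z$ with $\alpha$ a unit. Indeed, $T(y,x_\ell)=(1-t)\eps(y)=0$, so $T(y,L)=T(y,S^\ell)$. This ideal contains the unit $T(y,x)=-t\bar\alpha$, and Step 3 applies.

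The antilinear form $\phi(z)=\overline{\eps(z)}-T(x,z)$ on $M_m$ takes the value $1$ at $gx_1$. So the $\phi(x_i)$, $i\le m$, generate $S$. If one of them is a unit, take $z=x_i$. Otherwise $S$ has two maximal ideals. Choose $i<j$, with $j-i$ minimal, such that $\phi(x_i)$ lies outside one of them and $\phi(x_j)$ lies outside the other. The intermediate values lie in both ideals. Hence $\phi$ takes a unit value at
$$z=\sigma_{j-1}\cdots\sigma_ix_i=(1-t)(x_i+tx_{i+1}+\dots+t^{j-i-1}x_{j-1})+t^{j-i}x_j .\qedhere$$
\end{proof}

\begin{corollary}\label{c.dense}
The group $\Pi$ is dense in $\prod_S SK(S)$, the product being over all $p$ and all factors $S$.
\end{corollary}

\begin{proof}
The group $U(R)$ is dense in $\prod U(S)$. By Lemma \ref{l.U}, the closure of $\Pi$ therefore contains the product of the groups $\N$. Since $\det D(\alpha)=\alpha/\bar\alpha$, the quotient $SK(S)/\N$ is represented by the $D(\alpha)$ with $\alpha\in S^+$ and $\alpha\equiv1$. Applying \eqref{e.cell} to $n_1\,\eta(0,-(1-t)b)$ shows that $D(1+wb)\in\N$ whenever $b\in S^+$ and $1+wb$ is a unit. So the quotient is trivial if $\fa=S$.

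Let $\fa\ne S$. We have $S^+=\Z_p+wS^+$ and $S/\fa=\Z_p/f(1)$, hence $\alpha\in1+f(1)\Z_p+wS^+$. If $\deg f=2h$, then $t^{-h}f$ is a polynomial in $w$ with constant term $f(1)$. So $f(1)\in wS^+$, and the quotient is again trivial.

There remains $f=1+\dots+t^{d-1}$ with $d=2h$. The same argument applied to $t^{-h}(1+t)f$ gives $2d\in wS^+$. Moreover $t^h=-\sum_{|i|<h}t^i$ lies in $1-d+wS^+$. So the quotient is trivial for odd $p$. For the single factor with $p=2$ and $\fa\ne S$, it is generated by $D(t^h)$. In that factor, $\delta(\sigma_d^2u')=t(1-w)$, so $\sigma_d^2\in\N D(t)$ by \eqref{e.cell}. Thus $\sigma_d^d\in\Pi$ generates the quotient.
\end{proof}

\subsection{Congruence subgroups}

We use two theorems. Let $\mathbf G$ be the special unitary group of a nondegenerate isotropic hermitian form over a CM field, or a symplectic group over $\Q$. Assume that the sum of its ranks at the real places is at least $2$.
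\begin{itemize}
\item Arithmetic subgroups of the unipotent radicals of two opposite proper rational parabolic subgroups, inside a given arithmetic subgroup of $\mathbf G$, generate a subgroup of finite index. This is due to Tits, Vaserstein, Raghunathan and Venkataramana; see \cite{V1} and \cite[\S2]{V3}.
\item Every arithmetic subgroup of $\mathbf G$ contains a principal congruence subgroup. The congruence kernel is central \cite{BMS,Rag}, and the metaplectic kernel vanishes because $\mathbf G$ is not topologically simply connected at a real place \cite{PR}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t.SK}]
The algebra $R\otimes\Q$ is a product of fields $E_e=\Q[t]/(\Phi_e)$ with $e\mid d$ and $e>1$. Let $\mathbf G_e$ be the $\Q$-group of elements of determinant $1$ in $G_\ell(E_e)$. By Corollary \ref{c.dense}, it suffices to show that $\Pi$ contains a congruence subgroup of each factor $\mathbf G_e$. Our hypotheses give $\ell>2e$ whenever $e\in\{2,3,4,6\}$.

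Suppose that $e\nmid\ell$. Then $E_e^\ell=L\oplus E_ev_\ell$, and $\mathbf G_e$ is the special unitary group of $L$, or its symplectic group if $e=2$. The vector $u$ is isotropic. The total real rank is at least $2$: either there are two real places, or $\ell>2e$ and the rank is $\lceil \ell/e\rceil-1$. The elements of $U(R)$ with $y$ and $c$ supported on $E_e$ form an arithmetic subgroup of the unipotent radical of the stabilizer of $E_eu$. Conjugation by $\sigma_d$ gives one for the opposite parabolic subgroup. So the two theorems apply.

Suppose that $e\mid\ell$. Then $\ell-1>d$, and $\ell-1>2e$ if $e\in\{2,3,4,6\}$. Let $\mathbf N$ be the Heisenberg group of Eichler transformations defined with $(v_\ell,\eps)$ in place of $(u,\delta)$. The proof of Lemma \ref{l.move}(i) shows that $\mathbf G_e=\mathbf N\rtimes\mathbf G_e'$, where $\mathbf G'_e$ is the stabilizer of $x_\ell$. By the first case with $\ell-1$ strands, $\Pi$ contains a congruence subgroup of $\mathbf G'_e$.

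For $\lambda$ in a lattice of $E_e$, the element $\eta(\lambda v_\ell,0)$ belongs to $\Pi$. It is also the element of $\mathbf N$ with vector $-t\bar\lambda u$. The $\Gamma$-orbit of $u$ spans $L/E_ev_\ell$, which is the quotient of $\mathbf N$ by its center. So $\Pi\cap\mathbf N$ maps onto a lattice of this quotient, and commutators give a lattice of the center. Hence $\Pi\cap\mathbf N$ is arithmetic, and it is a congruence subgroup since $\mathbf N$ is unipotent. Thus $\Pi$ contains a congruence subgroup of $\mathbf G_e$.
\end{proof}

\subsection{Proof of Theorem \ref{t.A}}

We use Proposition \ref{p.ident}. For (b), a braid satisfies the stated condition with $j$ equal to its exponent sum. Conversely, given $g$, choose a braid with the prescribed permutation and with exponent sum $j$. It differs from $g$ by an element of $SK(\Z[\zeta])=\Pi$.

For (a), let $g\in G_\ell(\Z[t]/(t^{2k}-1))$. Since $T$ is unimodular, $\det g\cdot\overline{\det g}=1$. The squares of the coefficients of $\det g$ therefore sum to $1$, and $\det g=\pm t^j$.

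At $t=-1$, the map $g$ preserves the alternating form $T-\eps\otimes\eps$. For even $\ell$ this form is nondegenerate. For odd $\ell$ it is nondegenerate on $L$, and $g$ fixes $v_\ell\notin L$. So $\det g=1$ at $t=-1$, and $\det g=(-t)^j$.

At $t=1$, the matrix $g$ is integral, orthogonal and preserves $\eps$. It is thus a permutation matrix, of sign $(-1)^j$. After multiplication by a braid, $\det g=1$ and $g$ is the identity at $t=1$. By Theorem \ref{t.SK}, $g$ agrees with a pure braid modulo $1+\dots+t^{2k-1}$. The two also agree at $t=1$, so they are equal. \qed

\section{Two results on stabilizers}\label{s.stab}

Theorem \ref{t.hyp} below is a discrete counterpart of the result of \cite{AMY} that two vector stabilizers generate a special unitary group. Kneser \cite{Kn} used integral vector stabilizers in anisotropic spin groups. Chatterji and Venkataramana \cite{CV}, studying a question of Nori, derived superrigidity from noncompact isotropy groups and chains of conjugates of a subgroup. The proof of Proposition \ref{p.orbit} uses similar chains, together with unipotent flows as in Margulis's solution of the Oppenheim conjecture.

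\subsection{Setting}

\begin{itemize}
\item $E$ is a CM field with real subfield $F$, and $V$ is a hermitian space over $E$ which is \emph{definite at some place}. In particular, all its subspaces are nondegenerate.
\item $V_j$ is the completion at an archimedean place $j$, and $V_\R=\prod V_j$. The \emph{rank at $j$} is the smaller of the two indices of $V_j$.
\item $\mathbf G$ is $SU(V)$ viewed as a $\Q$-group, $G=\prod_jSU(V_j)$, and $G_J=\prod_{j\in J}SU(V_j)$.
\item $\tilde\Gamma\subset U(V)$ preserves a lattice over the integers of $E$, and $\Lambda$ is the stabilizer of this lattice in $SU(V)$. The group $\Gamma=\tilde\Gamma\cap\Lambda$ has finite index in $\tilde\Gamma$, since determinants are roots of unity.
\item A vector as a subscript denotes its stabilizer.
\end{itemize}

Let $E_0\subset E$ be a CM subfield and $\nu=[E:E_0]$. Let $A\subset V$ be an $E_0$-subspace such that $A\otimes_{E_0}E\to V$ is injective and the form on $A$ is a multiple of an $E_0$-valued hermitian form. Then $SU(A)$ is a $\Q$-subgroup of $\mathbf G$, acting $E$-linearly on $EA$ and trivially on $A^\perp$.

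\begin{definition}
The space $A$ is \emph{full} if $\Gamma$ contains an arithmetic subgroup of $SU(A)$.
\end{definition}

Fix a full $A$ and an embedding $E_0\subset\C$. Its $\nu$ extensions to $E$ define a set $J$ of $\nu$ places. The space $A_\C=A\otimes_{E_0}\C$ lies in $V_j$ for each $j\in J$, and $\fh=\su(A_\C)$ lies diagonally in the Lie algebra of $G_J$.

We use Ratner's theorem \cite{Rat} in the form given by Shah \cite[Proposition 3.2]{Sh}:
\begin{itemize}
\item[(R)] Let $Q\subset G$ be generated by unipotent one-parameter subgroups. Let $\mathbf S$ be the smallest $\Q$-subgroup whose real points contain $Q$, and let $\Delta$ be an arithmetic subgroup of $\mathbf S$. Then the closure of $\Delta Q$ contains $\mathbf S(\R)^\circ$.
\end{itemize}

\subsection{Orbits of isotropic vectors}

Fix $x\in V$, possibly zero, such that $x^\perp$ has rank at least $2$ at every $j\in J$. For a tuple $\xi$ of vectors of $(x^\perp)_\R$, let $\Xi_j$ be the span of their components in $V_j$. Call $\xi$ \emph{null} if every $\Xi_j$ is totally isotropic. In that case $0\in\overline{G_x\xi}$, because $G_x$ can multiply each $\Xi_j$ by any positive scalar.

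\begin{lemma}\label{l.finite}
Suppose that $0\in\overline{\Gamma_x\xi}$ for every null $s$-tuple $\xi$. Then, in any $\Gamma_x$-invariant lattice of $x^\perp$, the $s$-tuples with a given Gram matrix form finitely many $\Gamma_x$-orbits.
\end{lemma}

\begin{proof}
Otherwise, choose tuples $y_n$ in distinct orbits, each of minimal Euclidean norm in its orbit. Then $\|y_n\|\to\infty$, so a limit point $\xi$ of $y_n/\|y_n\|$ is null. Minimality gives $\|\gamma\xi\|\ge1$ for all $\gamma\in\Gamma_x$, a contradiction.
\end{proof}

Given isotropic lines $\Xi_j\subset(x^\perp)_j$ for $j\in J$, put $X_j=\C x+\Xi_j$. For $g\in G_J$ let
$$C_g=\{a\in A_\C:\ a\perp g_jX_j\text{ for all }j\in J\}.$$
Let $\Omega\subset G_J$ be the open set of $g$ such that $C_g$ has codimension $\sum_J\dim X_j$ in $A_\C$ and contains vectors of both signs. Elements of $G$ are said to lie in $\Omega$ when their projections do.

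\begin{proposition}\label{p.orbit}
Suppose that $\Gamma\cap\Omega$ is Zariski dense in $G_J$ for every choice of the lines $\Xi_j$. Then $0\in\overline{\Gamma_x\xi}$ for every null tuple $\xi$ with $\dim\Xi_j\le1$ for all $j\in J$.
\end{proposition}

\begin{proof}
Adding a vector to $\xi$, we may assume $\dim\Xi_j=1$ for $j\in J$. We show that the closed set
$$Z=\{g\in G_x:\ g\xi\in\overline{\Gamma_x\xi}\}$$
contains a neighborhood of $1$. Applied to the tuples $g\xi$ with $g\in Z$, this shows that $Z$ is open. Hence $Z=G_x$, which gives the proposition.

\emph{Step 1: unipotent stabilizers.} Let $K\subset G_J$ be the pointwise stabilizer of the $X_j$, with Lie algebra $\fk$. For $g\in\Omega$ put $\fl(g)=\fk\cap\Ad(g^{-1})\fh$. Then $\Ad(g)\fl(g)$ consists of the traceless skew-hermitian endomorphisms of $A_\C$ with image in $C_g$. Its dimension $\kappa=(\dim C_g)^2-1$ does not depend on $g\in\Omega$.

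This algebra is spanned by the nilpotent maps $i\langle\cdot,a\rangle a$, with $a\in C_g$ isotropic. By duality, this is the fact that a hermitian form vanishing on the null cone of an indefinite one is a multiple of it.

For $\gamma\in\Gamma\cap\Omega$, let $\mathbf S_\gamma$ be the smallest $\Q$-subgroup whose real Lie algebra $\fs_\gamma$ contains $\fl(\gamma)$. It lies in $\gamma^{-1}SU(A)\gamma\cap\mathbf G_x$, so $\Gamma_x$ contains an arithmetic subgroup of it. As $\fl(\gamma)$ annihilates $\xi$, (R) gives
\begin{equation}\label{e.ratner}
\mathbf S_\gamma(\R)^\circ\,\xi\subset\overline{\Gamma_x\xi}.
\end{equation}

\emph{Step 2: the $\fs_\gamma$ generate the Lie algebra $\fg_x$ of $G_x$.} Let $\fs$ be the algebra they generate. It is defined over $\Q$. The condition
$$\dim\big(\fs\cap\fk\cap\Ad(g^{-1})\fh\big)\ge\kappa$$
is Zariski closed and holds on $\Gamma\cap\Omega$, so it holds everywhere. Thus $\fl(g)\subset\fs$ for all $g\in\Omega$. Since $\Omega K=\Omega$, these algebras span an ideal $\mathfrak i$ of $\fk$.

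Fix $j\in J$, $g\in\Omega$ and a hyperbolic plane $P\subset C_g$. Choose a complement $Y$ of $\Xi_j$ in $X_j^\perp$ containing $g_j^{-1}P$. The $j$-th factor of $\fk$ is $\su(Y)\ltimes\fn$, where $\fn$ is the nilradical of the parabolic subalgebra of $\fg_j=\su((x^\perp)_j)$ stabilizing $\Xi_j$. The ideal $\mathfrak i$ contains an element whose $j$-th component is a nonzero element of the simple algebra $\su(Y)$. So it contains $\su(Y)$. It then contains $[\su(Y),\fn]$, which generates $\fn$. Hence $\fn\subset\fs_j:=\fs\cap\fg_j$.

The subspace $\fs_j$ of $\fg_j$ is defined over $F$. The Killing form is anisotropic over $F$, because $V$ is definite at some place. So $\fg_j=\fs_j\oplus\fs_j^\perp$. If $\fs_j^\perp\ne0$, then by Engel's theorem it contains a nonzero element centralizing $\fn$. This is impossible, since the centralizer of $\fn$ lies in $\fn$. So $\fs\supset\fg_j$, and $\fs=\fg_x$ by rationality.

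\emph{Step 3: moving the base point.} Choose $\gamma_1,\dots,\gamma_n\in\Gamma\cap\Omega$ such that the $\fs_{\gamma_i}$ generate $\fg_x$. Choose an open neighborhood $O$ of $1$ in $G_x$ with $\gamma_iO\subset\Omega$ for all $i$. For $g\in O$, the algebra attached in Step 1 to $g\xi$ and $\gamma_i$ is
$$\fl_i(g)=\Ad(g)\fk\cap\Ad(\gamma_i^{-1})\fh ,$$
and it has dimension $\kappa$.

Let $\mathbf S'$ be a $\Q$-subgroup not containing $\mathbf S_{\gamma_i}$, with Lie algebra $\fs'$. The condition $\dim(\fl_i(g)\cap\fs')\ge\kappa$ defines an algebraic subset of $G_x$ not containing $1$. Call $g$ \emph{generic} if it avoids all these countably many subsets. For generic $g\in O$, the $\Q$-group attached to $g\xi$ and $\gamma_i$ contains $\mathbf S_{\gamma_i}$.

Let $g\in Z\cap O$ be generic, and let $B\in\fs_{\gamma_i}$. By \eqref{e.ratner} for $g\xi$, the curve $\tau\mapsto\exp(\tau B)g$ lies in $Z$. It is analytic and passes through a generic point, so it is generic for all but countably many $\tau$.

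Consequently, the closure in $O$ of the set of generic points of $Z\cap O$ is invariant under the local flows of all the $\fs_{\gamma_i}$. It contains $1$. These right-invariant vector fields generate $\fg_x$, so by Chow's theorem it contains a neighborhood of $1$.
\end{proof}

\subsection{Two hyperplanes}

\begin{theorem}\label{t.hyp}
Suppose that $V$ has rank at least $2$ at some place $j$, and that two distinct $E$-hyperplanes $A,A'$ are full. Then $V$ is full.
\end{theorem}

\begin{proof}
Take $E_0=E$, $J=\{j\}$ and $x=0$. By Borel's density theorem, the Zariski closure of $\Gamma$ in $SU(V_j)$ contains $SU(A_\C)$ and $SU(A'_\C)$. These generate $SU(V_j)$. Indeed, $\su(V_j)=\fh\oplus\R\oplus A_\C$ is a sum of three nonisomorphic irreducible real $\fh$-modules. The first two summands preserve $A_\C$, and the third generates the whole algebra.

If $g\Xi_j\not\subset A_\C$, then $C_g$ is the orthogonal complement of the hyperbolic plane $A_\C^\perp+g\Xi_j$, so $g\in\Omega$. Thus $\Omega$ contains a nonempty Zariski open set, and Proposition \ref{p.orbit} applies.

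We now show that $0\in\overline{\Gamma\xi}$ for \emph{every} null tuple, by induction on $\dim\Xi_j$. If $\dim\Xi_j\ge2$, choose $0\ne a\in\Xi_j\cap A_\C$. The nilpotent element $N=i\langle\cdot,a\rangle a$ of $\fh$ annihilates $\xi$. Let $\mathbf S\subset SU(A)$ be the smallest $\Q$-subgroup containing $\exp(\R N)$. By (R), $\mathbf S(\R)^\circ\xi\subset\overline{\Gamma\xi}$.

The group $\mathbf S$ is reductive, because $\mathbf G(\Q)$ has no unipotent elements. By the Jacobson--Morozov theorem, its real Lie algebra contains an $\mathfrak{sl}_2$-triple $(N,B,N^-)$. This triple vanishes at the places other than $j$, because $N$ does. Since $N$ has rank one, $V_j$ is the sum of the standard module and a trivial one.

So, as $\tau\to+\infty$, the restriction of $\exp(-\tau B)$ to $\ker N\supset\Xi_j$ converges to a projection with kernel $\C a$. Hence $\overline{\Gamma\xi}$ contains a null tuple with smaller $\dim\Xi_j$, and the induction is complete.

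By Lemma \ref{l.finite}, $\Gamma$ has finitely many orbits in the $\Lambda$-orbit of a basis of $V$. Since $\Lambda$ acts freely on bases, $\Gamma$ has finite index in $\Lambda$.
\end{proof}

\subsection{Enlarging the field}

\begin{theorem}\label{t.field}
Suppose that:
\begin{itemize}
\item $A$ is full, $A_\C$ is indefinite, and $\dim A\ge2\nu+2$;
\item $\tilde\Gamma$ contains a complex reflection $s$ whose fixed hyperplane $v^\perp$ has rank at least $2$ at every $j\in J$;
\item $\Gamma$ is dense in $G_J$ for the ordinary topology.
\end{itemize}
Then $V$ is full.
\end{theorem}

\begin{proof}
Let $x=0$ or $x\in\Lambda v$. To apply Proposition \ref{p.orbit}, we only need $\Omega\neq\emptyset$. Fix a hyperbolic plane $P\subset A_\C$. Each $X_j^\perp$ contains a hyperbolic plane, so by Witt's theorem we can choose $g_j$ with $g_jX_j\perp P$. The space $A_\C\cap P^\perp$ has dimension at least $2\nu\ge\sum\dim X_j$, and $SU(P^\perp)$ is Zariski dense in $SL(P^\perp)$. So, after composing the $g_j$ with generic elements of $SU(P^\perp)\subset SU(V_j)$, the orthogonal projections give an injection $\bigoplus g_jX_j\to A_\C\cap P^\perp$. Then $g\in\Omega$.

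By Lemma \ref{l.finite}, $\Gamma$ has finitely many orbits in $\Lambda v$. Likewise, for each $x\in\Lambda v$, the group $\Gamma_x$ has finitely many orbits of lattice vectors of given norm in $x^\perp$. Choose $v'\perp v$ such that $W=Ev+Ev'$ is indefinite at some place. Then $\Gamma$ has finitely many orbits in $\Lambda\cdot(v,v')$. In other words, $\Gamma\backslash\Lambda/\Lambda_{v,v'}$ is finite.

The group $\Lambda\cap SU(W)$ commutes with $\Lambda_{v,v'}$, so it permutes these double cosets by right multiplication. Some subgroup $\Delta$ of finite index fixes each of them. As $\Gamma\Lambda_v$ is a union of such double cosets, the group
$$\Lambda'=\{g\in\Lambda:\ \Gamma\Lambda_vg=\Gamma\Lambda_v\}$$
contains both $\Delta$ and $\Lambda_v$. By Borel's density theorem, some $g\in\Delta$ moves the line $Ev$. Then $\Lambda'$ contains $\Lambda_v$ and $\Lambda_{gv}$. By Theorem \ref{t.hyp}, applied to $\Lambda'$, it has finite index in $\Lambda$.

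Since $\Lambda'\subset\Gamma\Lambda_v$ and $\Lambda_v$ commutes with $s$, all $\Lambda'$-conjugates of $s$ lie in $\tilde\Gamma$. They generate an infinite group. Its intersection with $\Lambda'$ is an infinite normal subgroup of $\Lambda'$ contained in $\Gamma$. By Margulis's normal subgroup theorem \cite{Ma}, an infinite normal subgroup of an irreducible lattice of real rank at least $2$ has finite index.
\end{proof}

\section{Matrices in the case $\ell\le d$}\label{s.ind}

\subsection{Setting}

Let $E=\Q[t]/(\Phi_d)$, and let $V_\ell$ be $L\otimes E$ with the form $T/(1+t)$. We label the places by the fractions $\theta\in(0,1/2)$ of denominator $d$. For $\ell<d$, the space $V_\ell$ is definite at $\theta=1/d$, and we apply Section \ref{s.stab} with $\tilde\Gamma$ the image of $B_\ell$. The pair $(\ell,d)$ is arithmetic exactly when $V_\ell$ is full.

It suffices to prove Theorem \ref{t.B} for $\ell<d$. Indeed, $\ell>d$ is covered by Theorem \ref{t.A}, and $\ell=d$ follows from $\ell=d-1$ because $V_d/\mathrm{rad}\simeq V_{d-1}$.

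\begin{lemma}\label{l.dense}
Let $d\ge16$ be even, $4\le\ell<d$, and let $J$ be a set of places. The image of $\Gamma$ in $G_J$ is discrete or dense. It is dense if $\theta<1/3$ for all $\theta\in J$.
\end{lemma}

\begin{proof}
By \cite{AMY}, $\Gamma$ is Zariski dense in each $SU(V_j)$.\footnote{The pair $(\ell,d)=(3,10)$ must be excluded from the density statements of \cite{AMY}: the form is definite at both places, so the group is finite. This does not affect the values of $d$ used here.} If it were not Zariski dense in the product, Goursat's lemma would make two of the projective representations isomorphic or dual. The eigenvalues $-t,1,\dots,1$ of $\sigma_1$ exclude this. (See also \cite{MN}.)

So the identity component of the closure of $\Gamma$ in $G_J$ is a subproduct. If the image is not discrete, this subproduct contains a nontrivial element of $\Gamma$. That element is nontrivial at every place, so the subproduct is $G_J$.

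If $\theta<1/3$ on $J$, then $V_3$ is definite on $J$ and the image of $B_3$ is bounded there. This image is infinite, since it is irreducible and $V_3$ is indefinite at the place $1/2-1/d$ or $1/2-2/d$.
\end{proof}

\subsection{Cables}

The space $V_\ell$ is the first homology of a disc with $\ell$ punctures, with coefficients in a local system of holonomy $t$ around each puncture \cite{Mc}. Enclose consecutive groups of $a_1,\dots,a_n$ punctures in disjoint discs, all inside one larger disc. Since $\ell<d$, the holonomy along each boundary circle is nontrivial. By Mayer--Vietoris, $V_\ell$ is then the orthogonal sum of the homologies of the pieces. Let $V(a_1,\dots,a_n)$ be the summand, of dimension $n-1$, given by the disc with $n$ holes.

The pure braids of the small discs act on this summand by the Deligne--Mostow monodromy with holonomies $t^{a_i}$, which is irreducible. They act on each other summand by a power of $t$. So a subgroup of finite index acts trivially on the orthogonal complement. If all $a_i$ equal $p$, the summand is obtained by extension of scalars from the space $V_n$ over $\Q(t^p)$, up to a multiple of the form.

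At $t=e^{2\pi i\theta}$, the \emph{weights} $\mu_1,\dots,\mu_{n+1}$ are the fractional parts of the $a_i\theta$ and of $-\sum a_i\theta$. We use two facts from \cite{DM,Mo}.
\begin{itemize}
\item The indices of the form are $\sum\mu_i-1$ and $n-\sum\mu_i$.
\item Let $\sum\mu_i=2$, and fix a set of indices with equal weights. Suppose that, whenever $i\ne j$ and $\mu_i+\mu_j<1$, the number $(1-\mu_i-\mu_j)^{-1}$ is an integer, or is a half-integer with $i$ and $j$ in that set. Then the monodromy is a lattice in $PU(1,n-2)$.
\end{itemize}
If the second fact applies at one place and the form is definite at all the others, then $V(a_1,\dots,a_n)$ is full. Indeed, the integral unitary group is then discrete at that place, and it contains the monodromy.

\subsection{The induction step on $\ell$}

\begin{lemma}\label{l.grow}
Let $A\subset V_\ell$ be a full $E$-subspace, and let $y\in V_\ell$ be neither in $A$ nor orthogonal to $A$. Suppose that some $g\in\tilde\Gamma$ acts on $Ey$ and $y^\perp$ by two different scalars, and that $A+Ey$ has rank at least $2$ at some place. Then $V_\ell$ is full.
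\end{lemma}

\begin{proof}
The spaces $A$ and $gA$ are distinct full hyperplanes of $A+Ey$. So $A+Ey$ is full, by Theorem \ref{t.hyp}. If it is not $V_\ell$, some $e_i$ is neither in it nor orthogonal to it, because the $e_i$ span and consecutive ones are not orthogonal. We repeat the argument with $y=e_i$ and $g=\sigma_i$.
\end{proof}

In particular, if $V_n$ is full and $V_{n+1}$ has rank at least $2$ at some place, then $V_\ell$ is full for $n\le\ell<d$.

\subsection{The cases $d=5,8,9,10,12,14$}

Consider the following table.
$$\begin{array}{c|cccccc}
d&5&8&9&10&12&14\\ \hline
\theta&2/5&3/8&4/9&3/10&5/12&5/14\\
n&4&5&4&6&4&4\\
(1-2\theta)^{-1}&5&4&9&5/2&6&7/2
\end{array}$$
Let $3\le\ell\le n$. By \eqref{e.sign}, $V_\ell$ is definite at all places other than $\theta$. For $(\ell,d)=(3,10)$ it is definite everywhere, and there is nothing to prove. Otherwise the weights are $\theta,\dots,\theta,2-\ell\theta$. The number $1-\theta-(2-\ell\theta)=(\ell-1)\theta-1$ is negative or is the reciprocal of an integer. So $V_\ell$ is full; these are the cases known from \cite{DM,Mo}. This settles $d=5$.

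For $d=8,9,10,12$ we have $(n+1)\theta>2$. So $V_{n+1}$ has rank $2$ at $\theta$, and Lemma \ref{l.grow} gives all larger $\ell$.

Let $d=14$ and $\ell=6$. At $\theta=5/14$, the negative indices of $V_3,V_4,V_5,V_6$ are $1,1,1,2$. Let $y$ span the orthogonal complement of $\langle e_2,\dots,e_5\rangle$ in $V_6$. It is a negative vector. Its projection $y'$ to $V_4$ is nonzero and orthogonal to $e_2$ and $e_3$, hence positive. So $y-y'$ is negative, and $V_4+Ey$ has signature $(2,2)$. The full twist on the last five strands fixes $y$ and acts by $t^5$ on $y^\perp$. By Lemma \ref{l.grow}, $V_6$ is full, and hence so are $V_7,\dots,V_{13}$. This proves Theorem \ref{t.B}(a).

\subsection{The cases $d=18,30$}

For $(\ell,d)=(8,18)$, take $A=V(2,2,2,2)$. Here $\Q(t^2)=E$, and $A$ is full by the case $(4,9)$. It is indefinite at $\theta=5/18$.

For $(\ell,d)=(16,30)$, take $A=V(3,3,3,7)$. At $1/30$, $11/30$, $13/30$ and $-7/30$, the weights multiplied by $30$ are
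$$(3,3,3,7,14),\quad(3,3,3,17,4),\quad(9,9,9,1,2),\quad(9,9,9,11,22).$$
The first three give definite forms. The last satisfies the lattice condition, with values $5/2$ and $3$. So $A$ is full, and it is indefinite at $\theta=7/30$.

In both cases $\dim A=3$, $V_\ell$ has rank at least $2$ at $\theta$, and $\theta<1/3$. At this place, consider the vectors $y$ of norm $1$ that are not orthogonal to $A$ and for which $A_\C+\C y$ has signature $(2,2)$. They form a nonempty open subset of the vectors of norm $1$. By Lemma \ref{l.dense}, it contains some $\gamma e_1$ with $\gamma\in\Gamma$. Lemma \ref{l.grow}, with $g=\gamma\sigma_1\gamma^{-1}$, shows that $V_\ell$ is full.

\subsection{The induction step on $d$}

The six pairs $(\ell_0,d_0)$ of Theorem \ref{t.B}(b) are now known to be arithmetic. By \eqref{e.sign}, each has rank at least $2$ at some place. The following proposition, together with Lemma \ref{l.grow}, completes the proof of the theorem.

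\begin{proposition}
Let $(n,e)$ be a positive integer multiple of one of these six pairs. Suppose that it is arithmetic and has rank at least $2$ at some place. If $p\ge2$ and $2p+3\le n$, then $(pn,pe)$ has the same two properties.
\end{proposition}

\begin{proof}
Put $(\ell,d)=(pn,pe)$ and $E_0=\Q(t^p)$, so that $\nu\le p$. The summand $V(p,\dots,p)$ is spanned by a full $E_0$-space $A$ of dimension $n-1\ge2\nu+2$. Embed $E_0$ in $\C$ so that $A_\C$ has rank at least $2$.

At each $j\in J$, the space $V_\ell$ contains $A_\C$, so it has rank at least $2$. Its positive index is at least $3$, by \eqref{e.sign}. Hence $e_1^\perp$ has rank at least $2$ at $j$. By Theorem \ref{t.field} with $s=\sigma_1$, and Lemma \ref{l.dense}, it remains to show that $\Gamma$ is not discrete in $G_J$.

Suppose that $e\notin\{8,10,12\}$. Then $E_0$ has at least three archimedean places. As $e$ is even and $3n>e$, the space $A$ is indefinite at all of them except $1/e$. So an arithmetic subgroup of $SU(A)$ is an irreducible lattice with at least two noncompact factors. It is therefore not discrete in $SU(A_\C)\subset G_J$.

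Suppose that $e\in\{8,10,12\}$. Then $n=7$ and $p=2$. For $e=8$ we have $J=\{3/16,5/16\}$, and for $e=12$ we have $J=\{5/24,7/24\}$. In both cases the last assertion of Lemma \ref{l.dense} applies.

For $e=10$ we have $J=\{3/20,7/20\}$, and we use $V(1,1,3)$. At $3/20$, $7/20$ and $9/20$, its weights multiplied by $20$ are
$$(3,3,9,5),\qquad(7,7,1,5),\qquad(9,9,7,15).$$
So it is definite on $J$ and indefinite at $9/20$. Being irreducible, its monodromy is infinite. This gives an infinite subgroup of $\Gamma$ that is bounded in $G_J$.
\end{proof}

\end{document}
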